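\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Energy Controls Morse Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energy of a solution to the Allen-Cahn equation controls its Morse index. In the plane, {\bf bounded energy implies bounded index}, uniformly in the thickness $\eps$ of the interfaces. In particular, an entire solution with $2k$ ends has index at most $(Ck)^{Ck}$. In $\R^n$, $n\geq4$, we obtain the optimal bound $C\eps^{2-n}$, and for $n=3$ the same bound up to a logarithm. The main tool is a {\bf divergence identity} for the Newtonian potential of the energy density. With no stability or flatness hypothesis, it gives the optimal rate of equipartition, a uniform bound on the total mean curvature of level sets, and a {\bf codimension two} estimate for the set where the solution is not almost one dimensional. In the plane we also prove a pointwise {\bf curvature decay estimate}, by counting the collisions of clustering interfaces.
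\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of the Allen-Cahn equation has been guided by De Giorgi's analogue of the Bernstein problem.

\medskip
\noindent{\bf Conjecture.} {\em If $n\leq 8$, a bounded solution of $\Delta u=u^3-u$ in $\R^n$ which is strictly monotone in some direction depends on one variable only.}
\medskip

The cases $n=2,3$ are due to Ghoussoub-Gui \cite{GG} and Ambrosio-Cabr\'e \cite{AC}. Savin \cite{Sav} treated $n\le8$ under a limit assumption, and del Pino-Kowalczyk-Wei \cite{DKW} gave counterexamples for $n\geq9$. Recently, {\bf stable solutions} were classified in $\R^3$ \cite{L1,CFFFS}, and their classification up to $\R^7$, together with the full conjecture, was announced in \cite{OAI}.

For {\bf finite Morse index solutions}, Wang and Wei \cite{WW} proved that in $\R^2$ there are finitely many ends and the energy grows linearly. The corresponding energy bound is now known for $n=3$ \cite{LWWW} and for $4\leq n\leq 9$ \cite{LZ}. The local counterparts of these results are the curvature estimates and sheeting theorems for stable interfaces \cite{WW,WW2,CM,L2}.

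All of this work starts from information on the spectrum. For an arbitrary solution with bounded energy, the basic theorem is that of Hutchinson and Tonegawa \cite{HT}: as $\eps\to0$ the energy is equipartitioned and concentrates on a stationary integral varifold. This is a qualitative statement of first order. It leaves open the following converse to the results above.

\medskip
\noindent{\bf Question.} {\em Does the energy alone control the Morse index, and the second order geometry of the interfaces?}
\medskip

In the plane, each solution with $2k$ ends has finite index \cite{KLP}, and this index is at least $k-1$ \cite{Man}. For the integrable sine-Gordon equation it equals $k(k-1)/2$ \cite{LW}. To our knowledge, no upper bound in terms of $k$ was available for the standard potential. The difficulty is that these solutions do not form a compact family. Interfaces may cluster and interact at arbitrarily many length scales, and each interaction may create a negative direction. (Compare Gromov's question on the number of vertices of a geodesic net \cite{NP}.) In higher dimensions, counting eigenvalues in the transition region only bounds the index by $C\eps^{1-n}$.

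In this paper we answer the question in every dimension. We show that junctions, necks and strong interactions between interfaces are confined to a set of {\bf codimension two}. In dimensions $n\geq3$ this leads directly to the index bound. In the plane the weak interactions must also be counted. We do this by treating nearly parallel interfaces as {\bf repelling particles} on a line.

\section{Main results}

Let $W\in C^3([-1,1])$ be a double well potential:
\begin{itemize}
\item $W>0$ in $(-1,1)$, and $0$ is its only critical point there;
\item $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)=2$.
\end{itemize}
The model is $W(u)=(1-u^2)^2/4$. Let $g$ solve $g'=\sqrt{2W(g)}$, $g(0)=0$, and put $\sigma=\int_{-1}^1\sqrt{2W}$. The functions $g(a\cdot x+t)$, $|a|=1$, are the {\em one dimensional solutions}. Our only hypothesis is
\begin{itemize}
\item[{\bf (H)}] $0<\eps\leq1$, $\Lambda\geq2$, and $u_\eps:B_{10}\subset\R^n\to(-1,1)$ satisfies
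\[\eps\Delta u_\eps=\frac1\eps W'(u_\eps),\qquad \int_{B_{10}}\frac\eps2|\nabla u_\eps|^2+\frac1\eps W(u_\eps)\leq\Lambda .\]
\end{itemize}
Constants $C,c>0$ depend only on $n$ and $W$ unless indicated. They never depend on $\eps$ or $\Lambda$.

\subsection{Morse index}
Let $\ind(u_\eps;B_1)$ be the maximal dimension of a subspace of $C_c^1(B_1)$ on which $\int\eps|\nabla\xi|^2+\eps^{-1}W''(u_\eps)\xi^2$ is negative definite.

\begin{thm}\label{main1}
Under {\bf (H)},
\[\ind(u_\eps;B_1)\leq\begin{cases}(C\Lambda)^{C\Lambda},& n=2,\\ C\Lambda^3\eps^{-1}(1+|\log\eps|),& n=3,\\ C\Lambda^3\eps^{2-n},& n\geq4.\end{cases}\]
\end{thm}

An entire solution of $\Delta u=W'(u)$ in $\R^2$ has {\bf $2k$ ends} if it is asymptotic to one dimensional solutions along $2k$ half lines, as in \cite{DKP}. Its energy in $B_R$ is then $(2k\sigma+o(1))R$. Applying Theorem \ref{main1} to $u(x/\eps)$ and letting $\eps\to0$, we obtain

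\begin{coro}\label{ends}
A solution in $\R^2$ with $2k$ ends has Morse index at most $(Ck)^{Ck}$.
\end{coro}

Together with \cite{WW,Man}, this shows for the standard potential that a family of nonconstant planar solutions has uniformly bounded index if and only if it has a uniformly bounded number of ends.

\subsection{Second order estimates on interfaces}
Where $\nabla u\neq0$, put $\nu=\nabla u/|\nabla u|$, $B(u)=\nabla\nu$ and $H=\dv\nu$. Thus $|B(u)|$ dominates the second fundamental form of the level sets, and $H$ is their mean curvature.

\begin{thm}\label{main2}
Assume {\bf (H)}, $n\geq2$, and let $b,\delta\in(0,1)$. Then
\begin{gather}
\int_{B_1}\Big(\sqrt\eps|\nabla u_\eps|-\sqrt{2W(u_\eps)/\eps}\Big)^2\leq C\Lambda^2\eps,\label{m1}\\
\int_{B_1}|B(u_\eps)|^2\,\eps|\nabla u_\eps|^2\leq C\Lambda^2\eps^{-1},\label{m2}\\
\int_{-1+b}^{1-b}\int_{\{u_\eps=t\}\cap B_1}|H|\,d\mathcal H^{n-1}dt\leq C(b)\Lambda^2.\label{m3}
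\end{gather}
Moreover, for $\eps\le\eps(b,\delta)$ there are at most $C(b,\delta)\Lambda^2\eps^{2-n}$ balls of radius $\eps$ with the following property. If $x\in B_1$ lies outside these balls and $|u_\eps(x)|\leq1-b$, then $u_\eps(x+\eps\,\cdot)$ is $\delta$-close in $C^2(B_{1/\delta})$ to a one dimensional solution.
\end{thm}

In the plane we have a pointwise estimate.

\begin{thm}\label{main3}
Assume {\bf (H)} and $n=2$. There is a set $S_\eps$ of at most $(C\Lambda)^{C\Lambda}$ points such that, for every $b\in(0,1)$,
\[|B(u_\eps)(x)|\leq\frac{C(b)\,\eps}{\dist(x,S_\eps)^2}\]
whenever $x\in B_1$, $|u_\eps(x)|\leq1-b$ and $\dist(x,S_\eps)\geq C(b)\eps$.
\end{thm}

The second order estimate of \cite{WW} bounds $|B(u_\eps)|$ by $C\eps^{1/7}$, assuming stability and an a priori curvature bound. Theorem \ref{main3} needs neither, once a bounded number of points is removed.

\medskip
\noindent{\bf Remark.} Regard the planar saddle solution \cite{DFP} as a function on $\R^n$ and rescale it. Each of the four quantities in Theorem \ref{main2} then has exactly the stated order in $\eps$. The saddle is unstable, and multiplying an unstable direction by cutoffs in the other variables gives $c\eps^{2-n}$ negative directions with disjoint supports. So the powers of $\eps$ in Theorems \ref{main1} and \ref{main2} are optimal. We do not know whether the logarithm is needed when $n=3$. We also do not know the optimal growth in Corollary \ref{ends}; by \cite{LW} it can be quadratic.
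\medskip

The main idea for Theorem \ref{main2} is the following. Take $\eps=1$, let $e$ be the energy density and solve $\Delta\Phi=e$. Then
\[|\nabla^2\Phi-\nabla u\otimes\nabla u|^2+\Big(W(u)-\tfrac12|\nabla u|^2\Big)\big(e+|\nabla u|^2\big)\]
is a double divergence, and both terms are essentially nonnegative by Modica's inequality \cite{Mod}. This identity is a localized relative of Tartar's inequality for divergence free matrix fields \cite{Tar}, and of the use of Reilly's formula in \cite{CW}. A different compensation estimate, due to Serre \cite{Ser}, was applied to stable solutions in \cite{L2}. The substitution \eqref{Q} appears for the standard potential in \cite{LZ}, which follows \cite{OAI}.

For Theorem \ref{main3} we do not derive the Toda system of \cite{WW}, since its error terms would accumulate over long distances. We use instead the exact conservation of the stress tensor, through its Airy potential (compare \cite{Smy}). This assigns a momentum to each interface and an energy to each cluster. We then show by induction that clusters break up after boundedly many collisions. This part is inspired by the collision estimates for hard balls \cite{Vas,BFK}.

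\medskip
\noindent{\bf Organization of the paper.} Part I deduces Theorems \ref{main1} and \ref{main3} from two key estimates, Theorems \ref{key1} and \ref{key2}. Part II proves the first of these, and Theorem \ref{main2}. Part III proves the second.

\part{Morse index bounds}

\section{Preliminaries and the key estimates}

From now on $R=1/\eps$ and $u(x)=u_\eps(\eps x)$. Thus $\Delta u=W'(u)$ in $B_{10R}$, with energy at most $\Lambda R^{n-1}$. For bounded $R$ all our statements follow from interior elliptic estimates, so we assume that $R$ is large.

Let $h=\sqrt{2W}$. The functions $h,h',h''$ are always evaluated at $u$. Since $W\in C^3$, both $h'$ and $h''$ are bounded. Also $h'^2\to2$ at $\pm1$, $uh'\leq0$ and $|uh'|+h\geq c$. Put
\begin{gather*}
e=\tfrac12|\nabla u|^2+W(u),\qquad P=W(u)-\tfrac12|\nabla u|^2,\qquad T=eI-\nabla u\otimes\nabla u,\\
\Psi=g^{-1}(u),\qquad \rho=1-|\nabla\Psi|^2,\qquad d\mu=|P|h\,dx .
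\end{gather*}
The positive functions $1\pm u$ solve linear equations with bounded coefficients. By the Harnack inequality and Schauder estimates,
\begin{equation}\label{harnack}
|\nabla u|+|\nabla^2u|+|\nabla^3u|\leq Ch\quad\text{in }B_{10R-2}.
\end{equation}
Hence $h$ varies by a bounded factor on unit balls, $e$ is comparable to $h^2$, and $\nabla\Psi$, $\nabla^2\Psi$ are bounded. Direct computation gives
\begin{equation}\label{basic}
\dv T=0,\quad P=\tfrac12h^2\rho,\quad \Delta\Psi=h'\rho,\quad \Delta h=h\big(h'^2+hh''|\nabla\Psi|^2\big),
\end{equation}
and Bochner's formula for $\Psi$ reads
\begin{equation}\label{rho}
-\tfrac12\Delta\rho-h'\nabla\Psi\cdot\nabla\rho-hh''|\nabla\Psi|^2\rho=|\nabla^2\Psi|^2 .
\end{equation}

The next lemma is a local form of Modica's inequality; compare \cite{HT,L2}.

\begin{lem}\label{modica}
We have $P\geq-CR^{-2}$ in $B_{9R}$, and $\int_{B_r(x)}e\leq C\Lambda r^{n-1}$ for $x\in B_{8R}$, $r\leq R$.
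\end{lem}
\begin{proof}
Put $\xi=-P$ and $w=|\nabla u|$. Where $w\neq0$,
\[\Delta\xi=|\nabla^2u|^2-W'^2\geq w^{-2}|\nabla\xi+W'\nabla u|^2-W'^2\geq2w^{-2}W'\nabla u\cdot\nabla\xi .\]
Let $R'=19R/2$ and $d=(R'^2-|x|^2)/R'$. Suppose that $\xi d^2/(2-u^2)$ has a positive maximum $K$ in $B_{R'}$. At the maximum point, $\xi-K(2-u^2)d^{-2}$ has a local maximum. Insert the first and second order conditions in the inequality above. Since $uW'\leq0$, we get
\[|uW'|+w^2\leq C\Big(\frac{|W'|}{wd}+\frac wd+\frac1{d^2}\Big).\]
At this point $W<w^2/2$, so $|W'|\leq C(|uW'|+w^2)$. Therefore $wd\leq C$ and $K\leq C$, which proves the first claim. The second follows from the monotonicity formula
\[\frac d{dr}\Big(r^{1-n}\int_{B_r(x)}e\Big)=r^{1-n}\int_{\partial B_r(x)}u_r^2+r^{-n}\int_{B_r(x)}P\geq-CR^{-2}.\qedhere\]
\end{proof}

\begin{lem}\label{flat}
Given $b,\delta\in(0,1)$, there is $\eta(b,\delta)>0$ such that the following holds for $R\geq R(b,\delta)$. If $x\in B_{8R}$, $|u(x)|\leq1-b$ and $\mu(B_1(x))\leq\eta(b,\delta)$, then $u$ is $\delta$-close in $C^2(B_{1/\delta}(x))$ to a one dimensional solution.
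\end{lem}
\begin{proof}
Otherwise, translations of a sequence of counterexamples converge to an entire solution with $|u|<1$, $\rho\geq0$ and $\rho=0$ in $B_1$. By \eqref{rho} and the strong maximum principle, $\rho\equiv0$ and $\nabla^2\Psi\equiv0$. So the limit is one dimensional, a contradiction.
\end{proof}

Here are the two key estimates. Their proofs use only the present section.

\begin{thm}\label{key1}
For $n\geq2$, $\displaystyle\ \mu(B_{6R})+\int_{B_{5R}}h^2|\nabla^2\Psi|^2\leq C\Lambda^2R^{n-2}$.
\end{thm}

\begin{thm}\label{key2}
Let $n=2$ and fix a sufficiently small $b>0$. There are $C,L_0\geq1$, depending only on $W$ and $b$, with the following property. For each $\kappa_0\in(0,1)$ there are a set $S\ni0$ and a family of arcs in $\{u=0\}$, both of cardinality at most $(C\Lambda/\kappa_0)^{C\Lambda}$, such that, with $d_S=\dist(\cdot,S)$:
\begin{itemize}
\item[(i)] $|P|\leq\kappa_0^2\,d_S^{-2}$ in $B_{6R/5}$;
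\item[(ii)] each arc has its endpoints in $S$ and total curvature at most $1/10$, and the arcs have total length at most $C$ in any unit ball;
\item[(iii)] each point of $B_R$ with $|u|\leq1-b$ and $d_S\geq2L_0$ is within distance $L_0$ of an arc.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main3}]
In the plane, write $\nu=(\cos\theta,\sin\theta)$ locally. Then $\nabla P=\Delta u\nabla u-\nabla^2u\nabla u=|\nabla u|^2(\theta_{x_2},-\theta_{x_1})$, as observed in \cite[Section 6]{WW}. Hence, where $\nabla u\neq0$,
\begin{equation}\label{conj}
\dv\big(|\nabla u|^{-2}\nabla P\big)=0,\qquad |B(u)|=|\nabla u|^{-2}|\nabla P| .
\end{equation}
Take $S$ from Theorem \ref{key2} with $\kappa_0=1/2$, and let $b\in(0,1)$ now be arbitrary. If $x\in B_R$, $|u(x)|\leq1-b$ and $d_S(x)\geq C(b)$, then (i) and Lemma \ref{flat} give $|\nabla u|\geq c(b)$ on a ball of radius $c(b)$ about $x$. The gradient estimate for \eqref{conj} yields $|B(u)(x)|\leq C(b)d_S(x)^{-2}$. Rescaling gives the theorem.
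\end{proof}

\section{Index bounds: Proof of Theorem \ref{main1}}

Let $\cQ(\xi)=\int|\nabla\xi|^2+W''(u)\xi^2$. For $\varphi\in C_c^1(B_R)$ put $\cE(\varphi)=\int h^2|\nabla\varphi|^2$. By \eqref{basic}, $\Delta h-W''(u)h=-2Ph''$. Therefore
\begin{equation}\label{Q}
\cQ(h\varphi)=\cE(\varphi)+2\int Phh''\varphi^2\geq\cE(\varphi)-C\int\varphi^2d\mu .
\end{equation}
We first move the last integral to the transition region.

\begin{lem}\label{move}
There are $s,b_*\in(0,1)$, depending only on $n$ and $W$, and a measurable map $x\mapsto x^*$ from $B_R$ to $B_{R+C}$, with the following properties. We have $h(x)\leq Ce^{-c|x-x^*|}$, and either $h(x^*)\geq b_*$ or $|x^*|>R+1$. If $\bar\varphi(x)$ denotes the average of $\varphi$ over $B_s(x)$, then
\begin{equation}\label{Q2}
\cQ(h\varphi)\geq\tfrac12\cE(\varphi)-C\int_{B_R}\bar\varphi(x^*)^2\,d\mu(x).
\end{equation}
\end{lem}
\begin{proof}
Since $|P|h\leq Ch^3$, we have $\int(\varphi-\bar\varphi)^2d\mu\leq Cs^2\cE(\varphi)$. Fix $s$ small.

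By \eqref{basic}, $\Delta h\geq h$ where $h$ is small. Comparison with $\sum_i\cosh(y_i-x_i)$ gives a constant $L\geq1$ such that, whenever $h(x)$ is small, $B_L(x)$ contains a point where $h>2h(x)$. Put $x_0=x$. As long as $h(x_i)<b_*$ and $|x_i|\leq R+1$, let $x_{i+1}\in B_L(x_i)$ be the first point of a fixed dense sequence with $h(x_{i+1})>2h(x_i)$. The process stops at some $x_N=:x^*$, with $h(x)\leq C2^{-N}$ and $|x-x^*|\leq NL$.

For $i<N$ we have $c2^ih(x)\leq h\leq Cb_*$ on $B_{L+1}(x_i)$, and
\[|\bar\varphi(x_{i+1})-\bar\varphi(x_i)|^2\leq C\int_{B_{L+1}(x_i)}|\nabla\varphi|^2 .\]
By the Cauchy-Schwarz inequality,
\[h(x)^3|\bar\varphi(x)-\bar\varphi(x^*)|^2\leq Cb_*\sum_{i\geq0}(1+i)^28^{-i}\int_{B_{(i+2)L}(x)}h^2|\nabla\varphi|^2 .\]
The integral of the right hand side in $x$ is at most $Cb_*\cE(\varphi)$. Choose $b_*$ small and use \eqref{Q}.
\end{proof}

\subsection{The case $n\geq3$}
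Put $\ell_R=\log R$ if $n=3$, and $\ell_R=1$ if $n\geq4$.

\begin{lem}\label{cap}
If $x_0\in B_{R+C}$ and $h(x_0)\geq b_*$, then $\bar\varphi(x_0)^2\leq C\Lambda\ell_R\,\cE(\varphi)$.
\end{lem}
\begin{proof}
Note that $\tr T\geq h^2$ and $|T|\leq Ch^2$. Testing $\dv T=0$ with $\varphi^2x$ gives $\int h^2\varphi^2\leq CR^2\cE(\varphi)$.

Next let $r=|x-x_0|$ and $X=(x-x_0)\max\{r,1\}^{1-n}$. For $r<1$ we have $T:\nabla X=\tr T\geq h^2$. For $r>1$,
\[T:\nabla X=r^{1-n}\big(P+(n-1)u_r^2\big)\geq-CR^{-1}r^{1-n}h,\]
because $P\geq-C\min\{R^{-2},h^2\}$. Testing with $|\varphi|X$, we obtain
\[\int_{B_1(x_0)}h^2|\varphi|\leq C\int h^2|X||\nabla\varphi|+\frac CR\int_{\{r>1\}}h|\varphi|r^{1-n}.\]
Lemma \ref{modica} gives $\int_{B_R}h^2|X|^2\leq C\Lambda\ell_R$, and $\int_{\{r>1\}}r^{2-2n}\leq C$. Conclude by the Cauchy-Schwarz inequality.
\end{proof}

Suppose that $\cQ$ is negative definite on the span of $h\varphi_1,\dots,h\varphi_N$, where the $\varphi_i$ are orthonormal for $\cE$. By Lemma \ref{cap} and Bessel's inequality, $\sum_i\bar\varphi_i(x^*)^2\leq C\Lambda\ell_R$ for every $x\in B_R$. (The sum vanishes if $|x^*|>R+1$.) Summing \eqref{Q2} over $i$ and using Theorem \ref{key1}, we get
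\[N\leq C\Lambda\ell_R\,\mu(B_R)\leq C\Lambda^3\ell_RR^{n-2}.\]

\subsection{The case $n=2$}
Fix $b$ so small that $\cN=\{|u|\leq1-b\}$ contains the unit neighborhood of $\{h\geq b_*\}\cap B_{2R}$. Apply Theorem \ref{key2}, with $\kappa_0$ to be chosen. Since $|P|\leq\min\{C,\kappa_0^2d_S^{-2}\}$, Lemma \ref{move} and Fubini's theorem give
\begin{align*}
\int_{B_R}\bar\varphi(x^*)^2d\mu(x)&\leq C\int_{\cN}\varphi(z)^2\int_{B_R}|P(x)|e^{-c|x-z|}dx\,dz\\
&\leq C\kappa_0^2\int_{\cN\cap\{d_S\geq L_1\}}\frac{\varphi^2}{(1+d_S)^2}+C\int_{\cN\cap\{d_S<L_1\}}\varphi^2,
\end{align*}
for some $L_1=L_1(\kappa_0)\geq2L_0$. We impose two families of linear conditions on $\varphi$.

First, $\varphi$ has mean zero on each square of a fine grid which meets $\cN\cap\{d_S<L_1\}$. By the Poincar\'e inequality, the last term then contributes at most $\cE(\varphi)/8$ to \eqref{Q2}. This takes $C(\kappa_0)\#S$ conditions.

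Second, let $\tilde\varphi(z)$ be the average of $\varphi$ over $B_1(z)$. For each arc $\Gamma$ and each $z_0\in S$, we require $\tilde\varphi=0$ at a point of $\Gamma$ nearest to $z_0$. Every $z\in\Gamma$ is then within arclength $3d_S(z)$ of a zero of $\tilde\varphi$. Within bounded distance of the arcs we have $h\geq c$. Using (ii), (iii), the Poincar\'e inequality and the one dimensional Hardy inequality,
\begin{align*}
\int_{\cN\cap\{d_S\geq L_1\}}\frac{\varphi^2}{(1+d_S)^2}&\leq C\cE(\varphi)+C\sum_\Gamma\int_\Gamma\frac{\tilde\varphi^2}{(1+d_S)^2}\\
&\leq C\cE(\varphi)+C\sum_\Gamma\int_\Gamma|\nabla\tilde\varphi|^2\leq C\cE(\varphi).
\end{align*}
This constant does not depend on $\kappa_0$. So we may fix $\kappa_0=\kappa_0(W)$ such that $\cQ(h\varphi)\geq\cE(\varphi)/4$ on a subspace of codimension at most $(C\Lambda)^{C\Lambda}$. Theorem \ref{main1} is proved. \qed

\part{Integral estimates on interfaces}

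\section{A divergence identity: Proof of Theorem \ref{key1}}

Let $\Phi$ solve $\Delta\Phi=e$ in $B_{8R}$, with $\Phi=0$ on the boundary. The Green function is at most $C|x-y|^{2-n}$ if $n\geq3$, and at most $C\log(16R/|x-y|)$ if $n=2$. So Lemma \ref{modica} gives
\begin{equation}\label{Phi}
|\Phi|\leq C\Lambda R,\qquad\int_{B_{8R}}|\nabla\Phi|^2=-\int_{B_{8R}}\Phi e\leq C\Lambda^2R^n .
\end{equation}

\begin{lem}\label{identity}
The symmetric matrix field $Y=\nabla^2\Phi+eI-2\nabla u\otimes\nabla u$ is divergence free, and
\[|\nabla^2\Phi-\nabla u\otimes\nabla u|^2+P\big(e+|\nabla u|^2\big)=Y:\nabla^2\Phi=\dv\dv(\Phi Y).\]
\end{lem}
\begin{proof}
We have $\dv Y=2\nabla e-2\dv(\nabla u\otimes\nabla u)=2\dv T=0$, which gives the second equality. Also
\[Y:\nabla^2\Phi=|\nabla^2\Phi|^2-2\nabla^2\Phi(\nabla u,\nabla u)+e^2=|\nabla^2\Phi-\nabla u\otimes\nabla u|^2+e^2-|\nabla u|^4,\]
and $e-|\nabla u|^2=P$.
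\end{proof}

{\bf Step 1.} Take a cutoff $\zeta\in C_c^\infty(B_{8R})$, equal to $1$ on $B_{7R}$, with $|\nabla^i\zeta|\leq CR^{-i}$ for $i\leq3$. By Lemma \ref{identity} and one more integration by parts,
\begin{align*}
\int\zeta P(e+|\nabla u|^2)\leq\int\Phi\,Y:\nabla^2\zeta={}&\int\Phi\,(eI-2\nabla u\otimes\nabla u):\nabla^2\zeta\\
&-\int\nabla^2\zeta(\nabla\Phi,\nabla\Phi)-\int\Phi\nabla\Phi\cdot\nabla\Delta\zeta .
\end{align*}
By \eqref{Phi}, each of these three terms is $O(\Lambda^2R^{n-2})$. The negative part of $P$ contributes $O(\Lambda R^{n-3})$, by Lemma \ref{modica}. Therefore
\begin{equation}\label{h4}
\int_{B_{7R}}|\rho|h^4\leq C\Lambda^2R^{n-2}.
\end{equation}

{\bf Step 2.} We now lower the power of $h$. For $a\in\{2,3\}$,
\[\Delta h^a=a\dv(h'h^a\nabla\Psi)=ah^a\big[hh''|\nabla\Psi|^2+h'^2\big(1+(a-1)|\nabla\Psi|^2\big)\big].\]
Multiply \eqref{rho} by $\zeta h^a$, where $\zeta$ is a cutoff at scale $R$, and move all derivatives off $\rho$. The terms with derivatives of $\zeta$ are bounded by $CR^{-1}\int h^2\leq C\Lambda R^{n-2}$. We obtain
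\begin{multline}\label{weighted}
\int\zeta h^a|\nabla^2\Psi|^2+\Big(\frac a2-1\Big)\int\zeta h^ah'^2\rho\big(1+(a-1)|\nabla\Psi|^2\big)\\
=-\frac a2\int\zeta h^{a+1}h''\rho|\nabla\Psi|^2+O(\Lambda R^{n-2}).
\end{multline}
First take $a=3$, with $\zeta=1$ on $B_{6R}$ and supported in $B_{7R}$. The right hand side is controlled by \eqref{h4}. The negative part of $\rho$ contributes at most $CR^{-2}\int_{B_{7R}}h\leq C\Lambda R^{n-2}$ on the left. Since $h'^2+h\geq c$, we conclude that
\[2\mu(B_{6R})=\int_{B_{6R}}|\rho|h^3\leq C\Lambda^2R^{n-2}.\]
Then take $a=2$, with $\zeta=1$ on $B_{5R}$ and supported in $B_{6R}$. This gives the bound on $h^2|\nabla^2\Psi|^2$. \qed

\section{Second order estimates: Proof of Theorem \ref{main2}}

Using $\nabla u=h\nabla\Psi$, $\Delta\Psi=h'\rho$ and $h'^2+h\geq c$, we have
\[(|\nabla u|-h)^2\leq h^2\rho^2\leq Ch^2|\nabla^2\Psi|^2+C|\rho|h^3,\qquad|B(u)|^2|\nabla u|^2\leq h^2|\nabla^2\Psi|^2 .\]
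So \eqref{m1} and \eqref{m2} follow from Theorem \ref{key1} by rescaling.

Where $\rho\leq1/2$,
\[|H||\nabla u|=h\Big|h'\rho+\frac{\partial_\nu\rho}{2|\nabla\Psi|}\Big|\leq C(|\rho|+|\nabla\rho|).\]
Where $\rho>1/2$, we have $|H||\nabla u|\leq C|\nabla^2u|\leq C\rho$. The coefficients of \eqref{rho} are bounded, so the interior $W^{1,1}$ estimate gives
\[\int_{B_1(x)}|\nabla\rho|\leq C\int_{B_2(x)}|\rho|+|\nabla^2\Psi|^2 .\]
Sum over a cover of $\{|u|\leq1-b\}\cap B_R$ with bounded overlap, noting that $h\geq c(b)$ on the doubled balls. By Theorem \ref{key1}, the integral of $|H||\nabla u|$ over this set is at most $C(b)\Lambda^2R^{n-2}$. The coarea formula and rescaling give \eqref{m3}.

Finally, by Lemma \ref{flat}, each point $x$ at which the last assertion fails has $\mu(B_1(x))>\eta(b,\delta)$. Theorem \ref{key1} and Vitali's covering lemma finish the proof. \qed

\part{Decay estimate in the plane: Proof of Theorem \ref{key2}}

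In this part $n=2$, and $b$ is a fixed small constant on which $C$ and $c$ may depend. We write
\[Z=\{u=0\},\quad v=1-|u|,\quad\cN=\{v\geq b\},\quad\cD=\{|\nabla\Psi|^2\leq1/2\},\quad\cL=\Delta-W''(u).\]
For a unit vector $\tau$, $u_\tau$ is the directional derivative, so that $\cL u_\tau=0$.

\section{The discrepancy and the nodal set}

In $\{v<b\}$ we have $\Delta v=(2+O(v))v$ and $W''(u)=2+O(v)$. Hence $\cL v=O(v^2)$ and $\cL(v^2)\geq v^2$. For a suitable $K=K(W)$, the functions $v_\pm=v\pm Kv^2$ therefore satisfy
\begin{equation}\label{barrier}
\cL v_-\leq0\leq\cL v_+,\qquad v/2\leq v_\pm\leq2v\qquad\text{in }\{v<b\}.
\end{equation}
If $O\subset\{v<b\}$ is open and $\cL\xi\geq0$ in $O$, then comparison with a translate of $\cosh x+\cosh y$ gives
\begin{equation}\label{mp}
\xi(z)\leq C\sup_{z'\in\partial O}\max\{\xi(z'),0\}\,e^{-c|z-z'|},\qquad z\in O.
\end{equation}
In the same way, $v\leq Ce^{-c\min\{R,\dist(\cdot,\cN)\}}$ in $B_{8R}$.

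\begin{lem}\label{Pmax}
Let $O$ be open, $z\in O$ and $B_r(z)\subset B_{9R}$. If $|P|\leq K$ on $B_r(z)\cap(\partial O\cup(O\cap\cD))$, then $|P(z)|\leq K+Ce^{-cr}$.
\end{lem}
\begin{proof}
We may assume that $r$ is large. The function $f=(|P|-K)_+1_O$ is Lipschitz in $B_r(z)$ and supported in $\{|\nabla\Psi|^2\geq1/2\}$. On this set $|\nabla u|$ is comparable to $h$, and
\[\dv(h^{-2}u\nabla\Psi)=h^{-2}\big[h|\nabla\Psi|^2+|uh'|(3|\nabla\Psi|^2-1)\big]\geq ch^{-2}.\]
Let $\zeta$ be Lipschitz and vanish outside $B_r(z)$. Multiply the last inequality by $f^2\zeta^2$ and integrate by parts. Then test \eqref{conj} with $\operatorname{sgn}(P)f\zeta^2$. These two steps give
\[\int h^{-2}f^2\zeta^2\leq C\int h^{-2}|\nabla(f\zeta)|^2\leq C\int h^{-2}f^2|\nabla\zeta|^2 .\]
Take $\zeta=(e^{-a|\cdot-z|}-e^{-ar})_+$ with a small fixed $a>0$, so that $|\nabla\zeta|\leq a(\zeta+e^{-ar})$. Since $f\leq Ch^2$, we get $\int_{B_1(z)}f^2\leq Cr^2e^{-2ar}$. The Lipschitz constant of $f$ is bounded, so $f(z)\leq Ce^{-cr}$.
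\end{proof}

\begin{lem}\label{arcs}
There is $L_0\geq1$ such that, for every small $\eta>0$, there are a set $S_0\ni0$ and a family of arcs in $Z$, both of cardinality at most $C\Lambda^2/\eta$, with the following properties. Put $d_0=\dist(\cdot,S_0)$.
\begin{itemize}
\item[(a)] The arcs have their endpoints in $S_0$ and meet only there. Each has total curvature at most $\eta$. Their total length in a ball of radius $r\in[1,R]$ is at most $C\min\{r^2,\Lambda r\}$.
\item[(b)] Let $z\in\cN\cap B_{5R/2}$ and $d_0(z)\geq2L_0$. Then $|P(z)|\leq C\eta$, and $|\nabla u|\geq c$ on $B_c(z)$. Some point $z'$ of an arc satisfies $|z-z'|\leq L_0$ and $|\nu(z)-\nu(z')|\leq C\eta$, with $z'=z$ if $z\in Z$. Along any line through $z$ making a small angle with $\nu(z)$, $u$ passes monotonically through $[-1+b,1-b]$ within distance $L_0$ of $z$.
\end{itemize}
\end{lem}
\begin{proof}
Fix $\delta\ll b$ so small that $L=1/\delta$ is much larger than the length of $\{|g|\leq1-b/2\}$. Call $z\in\cN$ {\em regular} if $\mu(B_L(z))\leq\eta$. By Lemma \ref{flat}, $u$ is then $\delta$-close to a one dimensional solution in $B_L(z)$. Interior estimates for \eqref{conj} give
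\[|P|+|\nabla\nu|\leq C\mu(B_L(z))\quad\text{on }\cN\cap B_{L/2}(z).\]
By Theorem \ref{key1}, the other points of $\cN\cap B_{4R}$ are covered by at most $C\Lambda^2/\eta$ balls $\overline{B_{2L}}(z_i)$.

The part of $Z\cap B_{4R}$ outside these balls is an embedded curve, with total curvature at most $C\mu(B_{5R})\leq C\Lambda^2$. Its length in $B_r(z)$ is at most $C\int_{B_{r+1}(z)}e$. Keep the components which meet $B_{3R}\setminus\bigcup B_{2L+1}(z_i)$. Each of them is closed, or has length at least $R$, or has length at least $1$ inside $\bigcup B_{2L+1}(z_i)$. So there are at most $C\Lambda^2/\eta$ of them. Cut them into arcs of total curvature at most $\eta$. Let $S_0$ consist of $0$, the $z_i$ and all endpoints, and take $L_0=3L$.
\end{proof}

Almost straight arcs which do not cross are almost parallel. More precisely, let $z\in Z\cap B_{2R}$, $D\geq\eta^{-3}$, $d_0(z)\geq2D$ and $\eta\leq t\leq c$. No arc ends in $B_{2D}(z)$, so (a) and (b) give
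\begin{equation}\label{parallel}
\nu=\pm\nu(z)+O(t)\quad\text{on }\cN\cap B_{tD}(z).
\end{equation}

\section{Clustering interfaces}

Put $M=C_1\Lambda$ and $\vartheta=C_1M\eta$, where $C_1$ is a large constant. We take $\eta$ so small that $\vartheta$ is small too.

A {\bf bundle} consists of Cartesian coordinates $(x,y)$, a bounded open interval $I_0$, an affine function $D$ on $I_0$ with $|D'|\leq1$, and functions $f_1<\dots<f_m$ on $I_0$, with $m\leq M$, whose graphs lie in $Z\cap B_{2R}$. With $d(x)=\dist(x,\partial I_0)$, we require for all $x\in I_0$:
\begin{itemize}
\item[{\bf (B1)}] $D\geq\eta^{-3}$, $D\geq d/10$ and $d_0(x,f_1(x))\geq2D$;
\item[{\bf (B2)}] $|f_j'|\leq\vartheta$ for all $j$, and $f_m-f_1\leq\vartheta D$;
\item[{\bf (B3)}] $u(x,\cdot)$ has no zeros in $[f_1-\eta D,f_m+\eta D]$ other than the $f_j(x)$.
\end{itemize}

\begin{lem}\label{cover}
There are at most $(\Lambda/\eta)^C$ bundles such that each $z\in Z\cap B_{3R/2}$ with $d_0(z)\geq4\eta^{-3}$ lies on one of their graphs, at a point where $D\geq cd_0(z)$.
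\end{lem}
\begin{proof}
Let $z_0\in S_0$ be nearest to $z$, and put $r=d_0(z)\leq3R/2$. The {\em critical radii} of $z_0$ are $\eta^{-3}$, $R$, and the distances from $z_0$ to the arcs and to the other points of $S_0$. There are two cases.

{\bf Case 1.} There is no critical radius in $[\eta r,r/\eta]$. Then $r_1/\eta<r<\eta r_2$ for two consecutive critical radii, with $\eta^{-3}\leq r_1<r_2\leq R$. On the annulus $\{r_1/(4\eta)<|\cdot-z_0|<4\eta r_2\}$ we have $d_0\geq|\cdot-z_0|/2$. An arc which meets this annulus comes within distance $r_1$ of $z_0$, and has no endpoint in $\{r_1<|\cdot-z_0|<r_2\}$. So in the annulus, $Z$ consists of curves which cross it, each staying within angle $C\eta$ of a ray from $z_0$, in both position and direction. By the length bound there are at most $C\Lambda$ curves.

Put two rays in the same group if they are joined by a chain of rays with consecutive angles at most $C_2\eta$, where $C_2$ is large. Each group gives a bundle. Its origin is $z_0$, its $x$-axis is one of the rays, $I_0=(r_1/(2\eta),2\eta r_2)$ and $D=x/8$.

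{\bf Case 2.} Some critical radius $r_1$ lies in $[\eta r,r/\eta]$. Among all zeros $z$ with these $z_0$ and $r_1$, choose a maximal $\eta^2r_1/20$-separated set. It has at most $C\eta^{-6}$ points. For each such point $z'$, take $z'$ as origin and the $x$-axis tangent to $Z$. Put $D=d_0(z')/4$ and $I_0=(-\eta D,\eta D)$.

By \eqref{parallel} and the length bound, there are at most $C\Lambda$ zeros on the $y$-axis with $|y|\leq cD$. Take the maximal chain of these zeros which contains $0$ and has consecutive distances at most $4\eta D$. By \eqref{parallel}, the arcs through them form a bundle, and its graphs contain $Z\cap B_{\eta D/5}(z')$.
\end{proof}

For the rest of this section and the next, fix a bundle. Let $z=(x,f_1(x))$. By \eqref{parallel}, $|u_x|\leq C\vartheta$ on $\cN\cap B_{C_3\vartheta D}(z)$, for any fixed $C_3$. Apply \eqref{mp} to $\pm u_x-C\vartheta v_-$ on the rest of this ball. This gives $|u_x|\leq C\vartheta v+Ce^{-cC_3\vartheta D}$ in the ball of half the radius. On the other hand, $v\geq e^{-C\vartheta D}$ on $B_{5\vartheta D}(z)$ by \eqref{harnack}. Choosing $C_3$ large and using interior estimates, we obtain
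\begin{equation}\label{tilt}
|u_x|+|\nabla u_x|\leq C\vartheta v\quad\text{in }B_{4\vartheta D}(z).
\end{equation}

Consider the vertical segment in {\bf (B3)}. Away from its ends, it meets $\cN$ in $m$ intervals of bounded length, on each of which $u$ is monotone. Off these intervals, \eqref{tilt} gives
\begin{equation}\label{ode}
v_{yy}=(2+O(b+\vartheta))v,\qquad q_y=2+O(b+\vartheta)-q^2,\quad\text{where }q=v_y/v .
\end{equation}
So for $1\leq j<m$, $v(x,\cdot)$ has a unique minimum $\gamma_j(x)$ between $f_j$ and $f_{j+1}$. The function $\gamma_j$ is $C^1$, with $\gamma_j'=-v_{xy}/v_{yy}$. We call these $\gamma_j$ the {\em inner curves}. The {\em outer curves} are $\gamma_0=f_1-\sqrt D$ and $\gamma_m=f_m+\sqrt D$. Put
\[a_j(x)=v(x,\gamma_j(x)),\qquad A_j=a_{j-1}+a_j,\qquad\Omega_j=\{\gamma_{j-1}<y<\gamma_j\}.\]

\begin{lem}\label{slice}
\begin{itemize}
\item[(a)] On a vertical segment from $\gamma_{j-1}$ or $\gamma_j$ to $f_j$, $v$ is increasing, and $v(y')\leq Ce^{-|y-y'|}v(y)$ if $y'$ precedes $y$. In particular $v\leq Ce^{-|y-f_j|}$ in $\Omega_j$.
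\item[(b)] Each point of $\cD$ between $\gamma_0$ and $\gamma_m$ is within vertical distance $5$ of an inner curve.
\item[(c)] $|\gamma_j'|\leq C\vartheta$, $|a_j'|\leq C\vartheta a_j$, $a_j^2\leq C\vartheta$, and $a_0+a_m\leq Ce^{-\sqrt D}$.
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{ode}, $q_y\geq1/2$ where $|q|\leq6/5$. So in an inner gap, $|q|\geq6/5$ at distance at least $5$ from $\gamma_j$. Above $f_m$, we claim that $q\leq-6/5$ from the boundary of $\cN$ up to $\gamma_m$. Otherwise $q\geq6/5$ from $\gamma_m+5$ up to $f_m+\eta D-L_0$. Since $v\geq e^{-C\sqrt D}$ at $\gamma_m+5$ and $\eta D\gg\sqrt D$, this contradicts $v\leq1$. The same argument applies below $f_1$. This proves (a) and the last bound in (c).

Where $|q|\geq6/5$ we have $|\nabla\Psi|^2>1/2$, since $h^2=(2+O(b))v^2$. On $\cN$ we have $\rho=O(\eta)$. This proves (b).

The first two bounds in (c) follow from \eqref{tilt}. Finally, $W(u)-u_y^2/2$ is $O(\vartheta)$ at $f_j$, and its $y$-derivative is $u_yu_{xx}=O(\vartheta v^2)$. Integrating up to an inner curve gives $a_j^2\leq C\vartheta$.
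\end{proof}

\section{Interaction between interfaces}

Since $\dv T=0$, there is a function $U$ in $B_{10R}$ with $\nabla^2U=PI+\nabla u\otimes\nabla u$. Put
\[p_j(x)=\nabla U(x,\gamma_j(x)),\qquad\pi_j=p_j-p_{j-1}=\int_{\gamma_{j-1}}^{\gamma_j}(Pe_2+u_y\nabla u)\,dy .\]
We think of $x$ as time, of $\pi_j$ as the momentum of the $j$-th interface, and of $a_j^2$ as the repulsive force across the $j$-th gap.

For $\tau=(\cos\alpha,\sin\alpha)$, write $\tau^\perp=(-\sin\alpha,\cos\alpha)$. We always have $|p_j'|\leq Ca_j^2$. On an inner curve $u_y=0$, so $p_j'=(W+u_x^2/2,\ \gamma_j'(W-u_x^2/2))$. Thus
\begin{equation}\label{force}
\tau\cdot p_j'\geq ca_j^2\qquad\text{if }1\leq j<m\text{ and }|\alpha|\leq1/10 .
\end{equation}

Let $I_1=\{x\in I_0:d(x)>1/\eta\}$. We write $\omega$ for a quantity of the form $Ce^{-c\sqrt{d(x)}}$, where the constants may change from line to line.

\begin{prop}\label{layer}
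For $x\in I_1$ and $1\leq j\leq m$,
\begin{equation}\label{defect}
cA_j^2-\omega\leq\sigma-|\pi_j|\leq CA_j^2+\omega .
\end{equation}
At the points of $\cN\cap\Omega_j$ with abscissa $x$, the upward unit normal to the level sets of $u$ differs from $\pi_j/|\pi_j|$ by at most $C\vartheta^{1/4}A_j+\omega$.
\end{prop}
\begin{proof}
Translate so that $x=0$, and put $A=A_j(0)$. Let $\tau=(\cos\alpha,\sin\alpha)$ be tangent to the graph of $f_j$ at $0$, so that $|\alpha|\leq\vartheta$. Let $\ell=\min\{K\log(1/A),\sqrt{d(0)}\}$, where $K$ is a large constant. Then each of the finitely many terms $e^{-c\ell}$ below is at most $A^2+\omega$.

{\bf Step 1: the tangential derivative.} By Lemma \ref{slice}(c), $A_j^2\leq A^{1.9}$ on $[-4\ell,4\ell]$ when $\vartheta$ is small. Apply Lemma \ref{Pmax} in $\Omega_j$ with radius $\ell$, using Lemma \ref{slice}(b). This gives
\begin{equation}\label{Psmall}
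|P|\leq CA^{1.9}+\omega\quad\text{in }\Omega_j\cap\{|x|\leq2\ell\}.
\end{equation}
By \eqref{conj}, the same bound holds for $|\nabla\nu|$ on $\cN\cap\Omega_j\cap\{|x|\leq\ell\}$. After integration, on this set
\begin{equation}\label{near}
|u_\tau|+|\nu\cdot\tau|\leq CA^{3/2}+\omega .
\end{equation}
Apply \eqref{mp} to $\pm u_\tau$ on $(\Omega_j\setminus\cN)\cap\{|x|<\ell\}$. Near $\gamma_{j-1}$ and $\gamma_j$ we have $|u_\tau|\leq C\vartheta Ae^{C\vartheta|x|}$, by \eqref{tilt}. On the lateral sides, $|u_\tau|\leq Ce^{-|y-f_j|}$. Together with interior estimates, this gives at $x=0$
\[|u_\tau|+|\nabla u_\tau|\leq(CA^{3/2}+\omega)e^{-c|y-f_j|}+C\vartheta Ae^{-c\dist(y,\{\gamma_{j-1},\gamma_j\})}.\]
So the $L^1$ and $L^2$ norms of $|u_\tau|+|\nabla u_\tau|$ on the slice $(\gamma_{j-1},\gamma_j)$ are at most
\[N:=C\vartheta^{1/4}A+\omega .\]
By \eqref{Psmall} and $|P|\leq Cv^2$, we also have $\int|P|\,dy\leq(CA^{1.9}+\omega)^{0.9}\int Cv^{0.2}dy\leq N$. Therefore
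\begin{equation}\label{trans}
|\tau\cdot\pi_j|=\Big|\int(P\sin\alpha+u_\tau u_y)\,dy\Big|\leq CN .
\end{equation}

{\bf Step 2: reduction to one dimension.} Put $t=y\cos\alpha$ and $\psi(t)=u(0,y)$. Since $\cos^2\alpha\,\Delta=\partial_\tau^2-2\sin\alpha\,\partial_\tau\partial_y+\partial_y^2$, we have $\psi''=W'(\psi)+F$ with $\|F\|_{L^2}\leq CN$. Moreover,
\begin{align*}
\tau^\perp\cdot\pi_j&=\int\Big(W\cos\alpha+\frac{u_y^2-u_\tau^2}{2\cos\alpha}\Big)dy\\
&=\int h|\psi'|\,dt+\frac12\int(h-|\psi'|)^2dt+O(N^2).
\end{align*}
As $\psi$ is monotone, the first integral equals $\sigma-(a_{j-1}^2+a_j^2)/\sqrt2+O(A^3)$.

To estimate the second, consider one half of the slice. It runs from an endpoint $t_0$, where $v=a\in\{a_{j-1},a_j\}$, to the zero of $\psi$. Put $p=W(\psi)-\psi'^2/2$, so that $p'=-\psi'F$. Then
\[h-|\psi'|=\frac{2p(t_0)}{h+|\psi'|}-\frac2{h+|\psi'|}\int_{t_0}^t\psi'F .\]
By Lemma \ref{slice}(a), the last term is bounded by $Ce^{-|\cdot|}*|F|$, so its $L^2$ norm is at most $CN$.

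Suppose that $t_0$ lies on an inner curve. Then $p(t_0)=a^2+O(a^3)$. By \eqref{ode}, $h+|\psi'|\geq\lambda_0ae^{\lambda_0|t-t_0|}$ off $\cN$, with $\lambda_0=\sqrt2-O(b+\vartheta)$. On $\cN$ we have $h\geq c$. Hence
\[\frac12\int\Big(\frac{2p(t_0)}{h+|\psi'|}\Big)^2dt\leq\lambda_0^{-3}a^2+O(a^3)\leq0.4\,a^2 .\]
If $t_0$ lies on an outer curve, this integral is $O(a^2)$, and $a^2\leq\omega$.

Since $1.1\times0.4<1/\sqrt2$, these estimates give
\[cA^2-CN^2-\omega\leq\sigma-\tau^\perp\cdot\pi_j\leq CA^2+CN^2 .\]
Now $N^2\leq C\vartheta^{1/2}A^2+\omega$, and $0\leq|\pi_j|-\tau^\perp\cdot\pi_j\leq CN^2$ by \eqref{trans}. This proves \eqref{defect}. The last assertion follows from \eqref{near} and \eqref{trans}.
\end{proof}

The next lemma shows that the force decays exponentially when two interfaces move apart. For an interval $J$, write $d_J=\dist(\cdot,\partial J)$.

\begin{lem}\label{gap}
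Let $J\subset I_0$, $1\leq j<m$, $|\alpha|\leq1/10$ and $0<\delta'\leq\delta\leq C$. Suppose that over $J$ we have $-\delta\leq v_\tau\leq-\delta'$ on both curves $\{v=b\}$ between $f_j$ and $f_{j+1}$. Then, where $d_J\geq2$,
\[a_j'\leq-c\delta'a_j+Ce^{-cd_J},\qquad|\tau^\perp\cdot p_j'|\leq C\delta a_j^2+Ce^{-cd_J}.\]
If instead $\delta'\leq v_\tau\leq\delta$, the same holds with $-a_j'$ in place of $a_j'$.
\end{lem}
\begin{proof}
In the region between the two curves, apply \eqref{mp} to $v_\tau+c\delta'v_+$ and to $\pm v_\tau-C\delta v_-$. By \eqref{barrier} these are subsolutions, and they are nonpositive on the two curves. So on $\gamma_j$,
\[v_\tau\leq-c\delta'a_j+Ce^{-cd_J},\qquad|v_\tau|+|\nabla v_\tau|\leq C\delta a_j+Ce^{-cd_J}.\]
There $v_y=0$, so $v_\tau=a_j'\cos\alpha$ and $|\nabla u|\leq C|v_\tau|$. This gives the first inequality. With $X=(1,\gamma_j')$ we have
\[p_j'=PX+(\nabla u\cdot X)\nabla u,\qquad\tau^\perp\cdot X=\gamma_j'\cos\alpha-\sin\alpha=-v_{\tau y}/v_{yy}.\]
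Since $|P|\leq Ca_j^2$ and $v_{yy}\geq a_j$, the second inequality follows. The other case is symmetric.
\end{proof}

\section{Counting collisions}

Let $\lambda=c_0M^{-2}$, where $c_0$ is a small constant, and let $\kappa\in(0,1)$. We now fix $\eta=(c\kappa/M)^C$ so small that
\begin{equation}\label{choice}
\vartheta^{1/4}\leq\lambda,\qquad\omega\leq\kappa^2d^{-3}\quad\text{on }I_1 .
\end{equation}
A {\bf cluster} is a set of consecutive interfaces $\{l+1,\dots,l'\}$ in a bundle. It is {\bf isolated} on an interval $I\subset I_1$ if, for $j\in\{l,l'\}$, $l<i\leq l'$ and $x,x'\in I$,
\begin{equation}\label{iso}
a_j(x)\leq\frac\kappa{d_I(x)},\qquad|\pi_i(x')\cdot p_j'(x)|\leq\frac{\kappa^2}{d_I(x)^3}.
\end{equation}
These conditions bound the external force and the work that it does. They remain true on subintervals. By Lemma \ref{slice}(c) and {\bf (B1)}, the whole bundle is isolated on $I_1$.

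\begin{prop}\label{count}
Suppose that a cluster of $m'$ interfaces is isolated on $I$. Then $I$ can be divided into at most $(CM/\kappa)^{Cm'}$ intervals $I'$, on each of which
\begin{equation}\label{goal}
a_j\leq\frac{C\kappa}{\lambda\,d_{I'}},\qquad l\leq j\leq l' .
\end{equation}
\end{prop}
\begin{proof}
We use induction on $m'$. For $m'=1$ this is contained in \eqref{iso}. Let $m'\geq2$, put $\beta=\kappa/d_I$, and let $x_c$ be the midpoint of $I$. Sums in $i$ run over the cluster.

{\bf Step 1: conservation of energy.} Put $\Pi=\sum\pi_i=p_{l'}-p_l$, and choose $\tau$ with $\tau^\perp=\Pi(x_c)/|\Pi(x_c)|$. Let $\alpha_i(x)$ be the angle from $\tau^\perp$ to $\pi_i(x)$. Define
\[\delta(x)^2=\sum(A_i^2+\alpha_i^2),\qquad\delta_*=\delta(x_c),\qquad E=m'\sigma-\tau^\perp\cdot\Pi .\]
By Proposition \ref{layer}, all $\pi_i$ are almost vertical and $\delta^2\leq CM\vartheta\leq1$. Since
\[E=\sum\big[\sigma-|\pi_i|+|\pi_i|(1-\cos\alpha_i)\big],\]
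\eqref{defect} and \eqref{choice} give $c\delta^2-M\beta^2\leq E\leq C\delta^2+M\beta^2$. Integrating \eqref{iso} from $x_c$, we get
\begin{equation}\label{cons}
|E(x)-E(x_c)|\leq C\beta(x)^2,\qquad|\tau\cdot\Pi(x)|\leq C\beta(x).
\end{equation}
Therefore $\delta^2\leq C(\delta_*^2+M\beta^2)$ and $\delta_*^2\leq C(\delta^2+M\beta^2)$.

Let $I_*=\{\beta<\lambda\delta_*\}$. Its complement in $I$ consists of at most two intervals. On them $a_j\leq\delta\leq C\beta/\lambda$, which is \eqref{goal}. On $I_*$ we have $c\delta_*\leq\delta\leq C\delta_*$.

{\bf Step 2: the total force.} By \eqref{iso}, $\int_{I_*}(a_l^2+a_{l'}^2)\leq C\lambda\delta_*$. For $l<j<l'$ we have
\[\tau\cdot p_j=\tau\cdot p_l+\sum_{i\leq j}\tau\cdot\pi_i,\]
and the last sum is $O(\sqrt M\delta_*)$ on $I_*$. So \eqref{force} gives $\int_{I_*}a_j^2\leq C\sqrt M\delta_*$. We may therefore divide $I_*$ into at most $CM^2/\lambda$ intervals $J$ with
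\begin{equation}\label{smallforce}
\int_J\sum_{j=l}^{l'}a_j^2\leq\lambda\delta_* .
\end{equation}
On each $J$, every $\alpha_i$ varies by at most $C\lambda\delta_*$.

Note also that \eqref{goal} holds on any subinterval of $I_*$ of length at most $\kappa/\delta_*$, because $a_j\leq C\delta_*$. Let $K_1=(CM/\kappa)^C$ be a large number, chosen in Step 4. If $|J|\leq2K_1/\delta_*$, we cut $J$ into at most $3K_1/\kappa$ such subintervals. So assume that $J$ is longer.

{\bf Step 3: two interfaces separate.} By \eqref{smallforce}, there is $\bar x\in J$ with $\sum a_j^2\leq\lambda\delta_*^2$. Hence $\sum\alpha_i(\bar x)^2\geq c\delta_*^2$. By \eqref{cons}, $\sum|\pi_i|\sin\alpha_i=O(\lambda\delta_*)$. It follows that $\max\alpha_i-\min\alpha_i\geq cM^{-1/2}\delta_*$ at $\bar x$. So for some $l<j<l'$,
\[|\alpha_{j+1}(\bar x)-\alpha_j(\bar x)|\geq cM^{-3/2}\delta_* .\]
Choose $\tau_1$ so that $\tau_1^\perp$ bisects $\pi_j(\bar x)$ and $\pi_{j+1}(\bar x)$. By Step 2, Proposition \ref{layer} and \eqref{choice}, over all of $J$ the upward normal in $\cN\cap\Omega_i$ is within $C\lambda\delta_*$ of the direction of $\pi_i(\bar x)$.

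On the two curves $\{v=b\}$ which bound the $j$-th gap, $\nabla v$ points out of the gap and $|\nabla v|\geq c$. If $c_0$ is small, then $v_{\tau_1}$ has the same sign on both curves, and $\lambda\delta_*\leq|v_{\tau_1}|\leq C\delta_*$ there. So Lemma \ref{gap} applies.

Integrate its first inequality over an interval of length $d_J(x)/2$ with an endpoint at $x$, and use $a_j\leq C\delta_*$. For its second inequality, note that the direction of each $\pi_i(x')$, $x'\in J$, is within $C\delta_*$ of $\tau_1^\perp$. Where $d_J\geq4$ we obtain
\[a_j\leq C\delta_*e^{-c\lambda\delta_*d_J}+Ce^{-cd_J},\qquad|\pi_i(x')\cdot p_j'|\leq C\delta_*a_j^2+Ce^{-cd_J}.\]

{\bf Step 4: the cluster splits.} Choose $K_1$ so large that, on $J'=\{d_J>K_1/\delta_*\}$, these two bounds are at most $\kappa/d_J$ and $\kappa^2/d_J^3$ respectively. A power of $CM/\kappa$ suffices, since $\delta_*\leq1$. Then $\{l+1,\dots,j\}$ and $\{j+1,\dots,l'\}$ are both isolated on $J'$. Apply the induction hypothesis to each, and take the common refinement of the two partitions. Cut $J\setminus J'$ into short intervals, as in Step 2.

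The number $N(m')$ of intervals satisfies $N(m')\leq(CM/\kappa)^C\max_{m''<m'}N(m'')$. The constant in \eqref{goal} does not change in the induction. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key2}]
Take $\kappa=c_1\lambda\kappa_0$, with $c_1$ small. Use the arcs of Lemma \ref{arcs}. Then (ii) and (iii) hold for any $S\supset S_0$.

Apply Proposition \ref{count} on $I_1$ to each bundle of Lemma \ref{cover}. Let $S$ consist of $S_0$ and of the points of all the graphs lying over the division points and over the endpoints of $I_0$ and $I_1$. Then $\#S\leq(C\Lambda/\kappa_0)^{C\Lambda}$. We claim that
\begin{equation}\label{claim}
v(z)\leq\frac{Cc_1\kappa_0}{d_S(z)}\qquad\text{if }z\in\cD\cap B_{7R/5}\text{ and }d_S(z)\geq\eta^{-4}.
\end{equation}
Write $r=d_S(z)$, so that $r\leq7R/5$. If $\dist(z,\cN)\geq r^{1/3}$, the claim follows from the exponential decay of $v$.

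Otherwise there is a zero within distance $r^{1/3}+L_0$ of $z$. It lies on a graph of one of the bundles, at a point where $D\geq cr$. By the choice of $S$, the abscissa $x$ of $z$ lies in one of the intervals $I'$, with $d_{I'}(x)\geq r/4$. Since $\sqrt D\gg r^{1/3}$, the point $z$ lies between $\gamma_0$ and $\gamma_m$. By Lemma \ref{slice}(b), $v(z)\leq Ca_j(x)$ for some $j$. Now \eqref{goal} gives \eqref{claim}.

Finally, let $z\in B_{6R/5}$ with $d_S(z)\geq2\eta^{-4}$. Apply Lemma \ref{Pmax} with $O=\R^2$ and radius $d_S(z)/10$. By \eqref{claim} and $|P|\leq Cv^2$,
\[|P(z)|\leq Cc_1^2\kappa_0^2\,d_S(z)^{-2}+Ce^{-cd_S(z)}\leq\kappa_0^2\,d_S(z)^{-2}.\]
Now add to $S$ a $c\kappa_0$-net of its $2\eta^{-4}$-neighborhood. This can only decrease $d_S$, and it multiplies $\#S$ by at most $(C\Lambda/\kappa_0)^C$. Since $P$ is bounded, (i) then holds in this neighborhood as well.
\end{proof}

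\end{document}
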